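\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem{que}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}

\title{Poissonian pair correlation for finite Bernoulli convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Benjamini and Solomyak conjectured that, for almost every $\lambda\in(\frac12,1)$, the $2^N$ sums $\sum_{k<N}\omega_k\lambda^k$ with digits $\omega_k\in\{0,1\}$ have Poissonian local statistics. We prove this for the pair correlation, for almost every $\lambda\in(\frac12,\frac1{\sqrt2})$. The error term is exponentially small, and the asymptotic persists at distances exponentially smaller than the mean spacing. In the same range of parameters we deduce the Khintchine theorem for $\beta$-expansions conjectured by Baker.
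\end{abstract}

\maketitle

\section{Introduction}

Fix $\lambda\in(\frac12,1)$ and attach to each word $\omega\in\{0,1\}^N$ the point
\[
x_\omega=x_\omega(\lambda):=\sum_{k=0}^{N-1}\omega_k\lambda^k .
\]
The uniform measure $\nu_{\lambda,N}$ on these $2^N$ points is the \emph{finite Bernoulli convolution}. As $N\to\infty$ it converges weakly to the infinite Bernoulli convolution $\nu_\lambda$. Erd\H os \cite{Er} showed that $\nu_\lambda$ is singular when $1/\lambda$ is a Pisot number. Solomyak \cite{So} showed that for almost every $\lambda\in(\frac12,1)$ it has a density $f_\lambda\in L^2(\R)$. Much more is now known about $\nu_\lambda$; see for instance \cite{Ga,PS,Ho,Sh,KK}.

The limit measure describes the points $x_\omega$ only down to the scale $\lambda^N$. This paper is about the exponentially smaller scale $2^{-N}$, at which the individual points can be told apart. The basic statistic there is the \emph{pair correlation}
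\[
R_N(s,\lambda):=2^{-N}\,\#\bigl\{(\omega,\omega'):\ \omega\ne\omega',\ |x_\omega-x_{\omega'}|\le s2^{-N}\bigr\},\qquad s>0 .
\]
For $2^N$ independent samples from the density $f_\lambda$, this quantity would converge to $2s\|f_\lambda\|_2^2$. We call this limit \emph{Poissonian}.

Benjamini and Solomyak \cite{BS} conjectured, on numerical evidence, that for almost every $\lambda$ the points $x_\omega$ are locally distributed like a Poisson process. Some parameters must be excluded. If $1/\lambda$ is a Pisot number then $R_N(s,\lambda)\to\infty$, and if it is a Garsia number then $R_N(s,\lambda)=0$ for small $s$ \cite{Ga}. In support of the conjecture, they proved upper and lower bounds of order $s$ for \emph{averages} of $R_N(s,\lambda)$ over $\lambda$ in the transversality range $(\frac12,0.668)$. For an individual $\lambda$, such bounds do not even show that $R_N(s,\lambda)$ stays bounded. We know of no earlier proof of the Poissonian limit for any parameter.

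Here is our main result.

\begin{thm}\label{thm:main}
For almost every $\lambda\in(\frac12,\frac1{\sqrt2})$ there is $c>0$ such that, as $N\to\infty$,
\[
R_N(s,\lambda)=2s\,\|f_\lambda\|_2^2\,\bigl(1+O(2^{-cN})\bigr)
\qquad\text{uniformly for }2^{-cN}\le s\le 2^{cN}.
\]
\end{thm}

In particular, for all large $N$ two of the points are within $2^{-(1+c)N}$ of each other. The pigeonhole principle gives only $O(2^{-N})$.

The usual proof of a metric pair correlation theorem, as in Rudnick and Sarnak \cite{RS}, estimates the variance in the parameter. Here that would mean counting pairs of polynomials with coefficients $0,\pm1$ that have zeros within about $2^{-N}$ of each other. We avoid this by starting from an idea in Fu's work on linear response \cite[Section~4]{Fu}. Fu controls the product $\prod_k|\cos(\xi\lambda^k)|$ at a single large frequency by comparing the logarithm of its factor with a trigonometric polynomial. He then expands a moment and treats the nonconstant terms as oscillatory integrals \emph{in the parameter $\lambda$}. We apply this scheme to the whole product, rather than to a sixth moment of its logarithm, at frequencies $\xi\approx2^N$. For the oscillatory integrals we use a probabilistic version of the transversality method of \cite{PoS,So,PS}.

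On its own, this bounds the fluctuation of $R_N$ by a constant. The new step is to weight each pair $(\omega,\omega')$ by $z^J$, where $z$ is a complex number near $1$ and $J$ counts the disagreements among the last $n$ digits. Counting pairs shows that the weighted fluctuation is exponentially small when $|z|<1$. On the Fourier side, the weight costs only a factor $\exp(O(n|z-1|^{3/2}))$. Subharmonicity in $z$ then forces exponential decay at $z=1$.

\subsection{A local version and an application}

Since $f_\lambda$ is not constant, the Poisson model predicts that the close pairs are distributed in space with density proportional to $f_\lambda^2$. This is also true.

\begin{thm}\label{thm:local}
For almost every $\lambda\in(\frac12,\frac1{\sqrt2})$, every continuous function $h$ and every $s>0$,
\[
\lim_{N\to\infty}2^{-N}\sum_{\substack{\omega\ne\omega'\\ |x_\omega-x_{\omega'}|\le s2^{-N}}}h(x_\omega)=2s\int h\,f_\lambda^2\,dx .
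\]
\end{thm}

For $\Psi:\N\to[0,\infty)$, let $W_\lambda(\Psi)$ be the set of $x\in[0,\frac1{1-\lambda}]$ for which there are infinitely many $N$ and words $\omega\in\{0,1\}^N$ with $0\le x-x_\omega\le\Psi(N)$. Baker \cite{Ba1} proved a Khintchine theorem for these sets when $\beta=1/\lambda$ is a Garsia number, and conjectured that it holds for almost every $\beta\in(1,2)$. For typical $\lambda$ in the transversality range he obtained full measure under stronger divergence hypotheses on $\Psi$ \cite{Ba2,Ba3}. We need no such hypothesis.

\begin{thm}\label{thm:khintchine}
For almost every $\lambda\in(\frac12,\frac1{\sqrt2})$ the following holds for all $\Psi$. The set $W_\lambda(\Psi)$ is Lebesgue null if $\sum_N2^N\Psi(N)<\infty$, and has full measure in $[0,\frac1{1-\lambda}]$ otherwise.
\end{thm}

These theorems do not give the whole conjecture of Benjamini and Solomyak. We do not reach $\lambda\ge\frac1{\sqrt2}$; the obstruction is the contribution of almost double zeros in Lemma \ref{lem:count}. We do not treat correlations of higher order, and hence not the distribution of consecutive gaps. Also, we account for the varying density through Theorem \ref{thm:local}, and not by applying the distribution function of $\nu_\lambda$ to the points as in \cite{BS}.

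\begin{que}
Are the correlations of all orders Poissonian for almost every $\lambda$ in some interval?
\end{que}

The paper proceeds as follows. In \S\ref{sec:zeros} we show that almost double zeros are rare. In \S\ref{sec:average} we use this to average cosine products over the parameter. Theorems \ref{thm:main} and \ref{thm:local} are proved in \S\ref{sec:proof}, and Theorem \ref{thm:khintchine} in \S\ref{sec:khintchine}.

\section{Scarcity of almost double zeros}\label{sec:zeros}

The goal of this section is Proposition \ref{prop:double}, which bounds the probability that a random polynomial is small together with its derivative. We first fix some notation, which stays in force until the end of \S\ref{sec:proof}.

Let $L$ be a positive integer. Its value is an absolute constant, supplied by Lemma \ref{lem:majorant}, whose proof uses nothing else in the paper. Fix $\lambda_0$ and $\theta$ with
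\[
\tfrac12<\lambda_0<\theta<\tfrac1{\sqrt2},\qquad f_{\lambda_0}\in L^2 .
\]
Let $I\subset(\frac12,\frac1{\sqrt2})$ be a short closed interval centred at $\lambda_0$, and put $a=\min I$. Constants $C$ may depend on $L,\lambda_0,\theta$, and, once $I$ has been fixed in Proposition \ref{prop:double}, on $I$.

Let $\cQ$ be the set of polynomials with integer coefficients in $[-L,L]$ and nonzero constant term. Let $\cQ_M\subset\cQ$ consist of those whose coefficients of degree less than $M$ lie in $\{0,\pm1\}$. Derivatives of any fixed order are bounded on $[0,\frac34]$, uniformly over $\cQ$. Put
\[
\kappa(Q):=\min_{\lambda\in I}\bigl(|Q(\lambda)|+|Q'(\lambda)|^2\bigr).
\]

\subsection{Sublevel sets}

The first lemma excludes triple zeros. It is essentially a special case of the results of \cite{BBBP}, and we include a direct proof.

\begin{lm}\label{lem:triple}
There is $M_0$ such that, if $I$ is short enough, then for each $Q\in\cQ_{M_0}$ one of $|Q|,|Q'|,|Q''|$ is at least $\frac1{50}$ on all of $I$.
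\end{lm}

\begin{proof}
For $Q=\sum q_k\lambda^k$ we have
\[
30Q-12\lambda Q'+\lambda^2Q''=\sum_{k\ge0}(k-3)(k-10)\,q_k\lambda^k .
\]
Moreover,
\[
\sum_{k\ge1}|(k-3)(k-10)|\,2^{-k/2}=\frac{74+99\sqrt2}{8}<27 .
\]
Since $|q_0|=1$, the first expression has modulus at least $2$ on $[0,\frac1{\sqrt2}]$ when $M_0$ is large in terms of $L$. So one of $|Q|,|Q'|,|Q''|$ is at least $\frac1{45}$ at $\lambda_0$. The uniform bounds on derivatives finish the proof.
\end{proof}

\begin{lm}\label{lem:sublevel}
There is $r\ge1$ such that, for all $t>0$,
\[
\int_I\frac{d\lambda}{(1+t|Q(\lambda)|)^2}\le
\begin{cases}
Ct^{-1/r},& Q\in\cQ,\\
C\min\bigl(t^{-1/2},\ t^{-1}\kappa(Q)^{-1/2}\bigr),& Q\in\cQ_{M_0}.
\end{cases}
\]
\end{lm}

\begin{proof}
Let $\ell(\rho)=\Leb\{\lambda\in I:|Q(\lambda)|\le\rho\}$. The integral equals $\int_0^\infty2t(1+t\rho)^{-3}\ell(\rho)\,d\rho$. So it suffices to bound $\ell(\rho)$ by $C\rho^{1/r}$, by $C\rho^{1/2}$ and by $C\rho\,\kappa(Q)^{-1/2}$, respectively.

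If $Q\in\cQ$, then $|Q(0)|\ge1$ and $|Q|\le10L$ on the disc of radius $0.9$. By Jensen's formula, $Q$ has at most $r=r(L)$ zeros $z_i$ in the disc of radius $0.8$. Divide by the corresponding Blaschke product and apply Harnack's inequality. This gives $|Q(\lambda)|\ge C^{-1}\prod_i|\lambda-z_i|$ on $I$, and the first bound follows.

Now let $Q\in\cQ_{M_0}$, and note that $\kappa=\kappa(Q)\le C$. If $|Q|\ge\frac1{50}$ on $I$ or $|Q'|\ge\frac1{50}$ on $I$, then $\ell(\rho)\le C\min(1,\rho)$, which is enough. Otherwise $|Q''|\ge\frac1{50}$ on $I$, so $\ell(\rho)\le C\rho^{1/2}$. For $\rho\ge\kappa/2$ this is at most $C\rho\kappa^{-1/2}$. For $\rho<\kappa/2$ we have $|Q'|\ge(\kappa/2)^{1/2}$ wherever $|Q|\le\rho$. Since $Q$ has at most two intervals of monotonicity in $I$, again $\ell(\rho)\le C\rho\kappa^{-1/2}$.
\end{proof}

\subsection{The probability of a near tangency}

Let $p_1,p_2,\dots$ be independent random variables taking the values $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. The sum $\sum_{i\ge0}p_{i+1}\lambda_0^i$ is the difference of two independent samples from $\nu_{\lambda_0}$, so its density is at most $\|f_{\lambda_0}\|_2^2$. Truncating it, we get
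\begin{equation}\label{eq:anticonc}
\sup_{y\in\R}\PP\Bigl(\Bigl|\sum_{i=0}^{m-1}p_{i+1}\lambda_0^i-y\Bigr|\le t\Bigr)\le Ct\qquad\text{for }t\ge\lambda_0^m .
\end{equation}

\begin{prop}\label{prop:double}
If $I$ is short enough, the following holds for every $M\ge1$. Let $Q\in\cQ_M$ be random, with coefficients $p_1,\dots,p_{M-1}$ in degrees $1,\dots,M-1$ and with all other coefficients fixed arbitrarily. Then
\[
\PP\bigl(\kappa(Q)\le a^\ell\bigr)\le C\theta^\ell,\qquad 0\le\ell\le M .
\]
\end{prop}

\begin{proof}
Let $Q_k$ be the part of $Q$ of degree less than $k$. If $\kappa(Q)\le a^\ell$, then $|Q(\lambda)|\le\lambda^\ell$ and $|Q'(\lambda)|\le\lambda^{\ell/2}$ at some $\lambda\in I$. Also $|Q-Q_k|\le C\lambda^k$ and $|Q'-Q_k'|\le Ck\lambda^k$. Hence, with a constant $C_0$ depending only on $L$, the event
\[
\mathcal A_k:=\bigl\{\text{there is }\lambda\in I\text{ with }|Q_k(\lambda)|\le C_0\lambda^k\text{ and }|Q_k'(\lambda)|\le C_0\lambda^{k/2}\bigr\}
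\]
occurs for every $1\le k\le\ell$.

We claim that there is $C_1$, independent of $m$ and $I$, such that
\begin{equation}\label{eq:block}
\PP(\mathcal A_{k+m}\mid Q_k)\le C_1\lambda_0^m
\end{equation}
whenever $|I|\le\lambda_0^m$, $k\ge k_0(m)$ and $k+m\le M$. The constants $C$ in the next paragraph do not depend on $m$ or $I$.

Fix $Q_k$ and write $Q_{k+m}=Q_k+\lambda^kB$. Suppose that two blocks $B_1,B_2$ both lead to $\mathcal A_{k+m}$, with witnesses $\lambda_1\ge\lambda_2$. For $k\ge k_0(m)$ and $i=1,2$,
\[
|Q_k(\lambda_i)|\le C\lambda_1^k,\qquad
|Q_k'(\lambda_i)|\le C_0\lambda_1^{(k+m)/2}+Ck\lambda_1^k\le2C_0\lambda_1^{(k+m)/2}.
\]
If $k_0$ is large, Lemma \ref{lem:triple} forces $|Q_k''|\ge\frac1{50}$ on $I$. Therefore $\lambda_1-\lambda_2\le C\lambda_1^{(k+m)/2}$. As $Q_k'$ is monotone, we also get $|Q_k(\lambda_1)-Q_k(\lambda_2)|\le C\lambda_1^{k+m}$. It follows that
\[
\bigl|B_1(\lambda_1)-(\lambda_2/\lambda_1)^kB_2(\lambda_2)\bigr|\le C\lambda_1^m .
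\]
For $k\ge k_0(m)$ we have $1-(\lambda_2/\lambda_1)^k\le Ck\lambda_1^{(k+m)/2}\le\lambda_1^m$. The condition $|I|\le\lambda_0^m$ gives $\lambda_1^m\le C\lambda_0^m$ and $|B_i(\lambda_i)-B_i(\lambda_0)|\le C\lambda_0^m$. Thus $|B_1(\lambda_0)-B_2(\lambda_0)|\le C\lambda_0^m$. So all blocks leading to $\mathcal A_{k+m}$ have their values at $\lambda_0$ in one interval of length $C\lambda_0^m$, and \eqref{eq:block} follows from \eqref{eq:anticonc}.

Choose $m$ with $C_1\lambda_0^m\le\theta^m$, and then fix $I$ with $|I|\le\lambda_0^m$. Applying \eqref{eq:block} for $k=k_0,k_0+m,k_0+2m,\dots$, as long as $k+m\le\ell$, proves the proposition.
\end{proof}

\section{Averaging cosine products over the parameter}\label{sec:average}

In this section we bound the mean of a product of $N$ trigonometric polynomials evaluated along the progression $\xi\lambda^k$, for $\xi$ as small as about $2^N$. Expanding the product gives a sum over polynomials in $\lambda$. We sort these into good and bad ones in \S\ref{sec:goodbad}, show in \S\ref{sec:ibp} that the good ones oscillate, and collect the estimates in \S\ref{sec:moment}.

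Fix a smooth function $0\le\chi\le1$, supported in the interior of $I$ and equal to $1$ on an open interval $I_0\ni\lambda_0$. Throughout, $N$ is large.

\subsection{Good and bad polynomials}\label{sec:goodbad}

Let $0\le n<N$. We consider the nonzero polynomials $P=\sum_{k<N}p_k\lambda^k$ with
\[
p_k\in\{0,\pm1\}\quad(k<N-n),\qquad p_k\in\Z\cap[-L,L]\quad(N-n\le k<N).
\]
Given a function $v:\Z\cap[-L,L]\to[0,3]$, assign to $P$ the weight
\[
w_v(P):=\prod_{k<N-n}2^{-|p_k|}\prod_{N-n\le k<N}v(p_k).
\]
Write $P=\lambda^jQ$ with $Q\in\cQ$, and put $M=N-n-j$. We call $P$ \emph{good} if $M\ge M_0$ and $\kappa(Q)>a^M$, and \emph{bad} otherwise.

\begin{lm}\label{lem:count}
There is $\gamma_0>0$, with $2^{1-\gamma_0}a>1$, such that for $n\le\gamma_0N$ and $T\ge2^{(1-\gamma_0)N}$,
\begin{align}
\sum_{P\ \mathrm{bad}}w_v(P)\int_I\frac{d\lambda}{(1+T|P|)^2}&\le C2^{-\gamma_0N},\label{eq:bad}\\
\sum_{P\ \mathrm{good}}w_v(P)\int_I\frac{d\lambda}{(1+T|P|)^2}&\le C\,\frac{2^{N-n}}{T}\,\|v\|_{\ell^1}^n .\label{eq:good}
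\end{align}
\end{lm}

\begin{proof}
Note that $|P|\ge a^j|Q|$ on $I$, and that $\|v\|_{\ell^1}\le D:=3(2L+1)$. Fix $j$ with $M\ge M_0$, and fix the last $n$ coefficients. The factors $\prod_{k<N-n}2^{-|p_k|}$ of the polynomials so obtained add up to $2^{M-1}$. After normalization and conditioning on the sign $p_j$, they give exactly the law of $Q$ in Proposition \ref{prop:double}.

We begin with \eqref{eq:good}. Since $\theta<\frac1{\sqrt2}<\sqrt a$,
\[
\mathbb E\bigl[\kappa(Q)^{-1/2};\ \kappa(Q)>a^M\bigr]\le1+C\sum_{\ell=0}^{M-1}a^{-(\ell+1)/2}\theta^\ell\le C .
\]
By Lemma \ref{lem:sublevel}, the left side of \eqref{eq:good} is therefore at most
\[
C\|v\|_{\ell^1}^n\sum_j\frac{2^{N-n-j}}{Ta^j}.
\]
The sum converges because $2a>1$, which gives \eqref{eq:good}.

For \eqref{eq:bad}, put $\sigma=\max(\sqrt2\,\theta,(2a)^{-1/2})$, and observe that $\sigma<1$. By Proposition \ref{prop:double} and Lemma \ref{lem:sublevel}, the bad polynomials with a given $j$ and $M\ge M_0$ contribute at most
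\[
CD^n\,2^M\theta^M(Ta^j)^{-1/2}\le CD^n2^{\gamma_0N/2}(\sqrt2\,\theta)^M(2a)^{-j/2}\le CD^n2^{\gamma_0N/2}\sigma^{N-n}.
\]
There are at most $N$ values of $j$. The polynomials with $M<M_0$ have total weight at most $CD^n$. By the first case of Lemma \ref{lem:sublevel}, they contribute at most
\[
CD^n(Ta^N)^{-1/r}\le CD^n(2^{1-\gamma_0}a)^{-N/r}.
\]
Both totals are at most $C2^{-\gamma_0N}$ if $\gamma_0$ is small enough.
\end{proof}

\subsection{Integration by parts in the parameter}\label{sec:ibp}

\begin{lm}\label{lem:ibp}
Let $\psi$ be a Schwartz function whose Fourier transform vanishes near $0$. For every good $P$, every $T\ge2^{(1-\gamma_0)N}$ and every $A>0$,
\[
\Bigl|\int\chi(\lambda)\,\psi(TP(\lambda))\,d\lambda\Bigr|\le C_{\psi,A}\,2^{-AN}.
\]
\end{lm}

\begin{proof}
Put $y=a^N/N^2$ and $\kappa=\kappa(Q)$. The number $Ty\ge(2^{1-\gamma_0}a)^N/N^2$ is exponentially large, so it suffices to bound the integral by $C_k(Ty)^{-k}$ for every $k$. Let $\zeta$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. By the decay of $\psi$, we may replace $\chi$ by $b=\chi\cdot\zeta(P/y)$.

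As $P$ is good, $y\le\lambda^j\kappa/N^2$ on $I$. On the support of $b$ we thus have $|Q|\le2\kappa/N^2$, and hence $|Q'|^2\ge(1-2/N^2)\kappa$. Now $P'=\lambda^j(Q'+jQ/\lambda)$ and $\kappa\le C$, so there
\[
|P'|\ge\tfrac12\lambda^j\sqrt\kappa,\qquad |P^{(i)}|\le C_iN^i\lambda^j .
\]
Consequently the functions
\[
g:=\frac y{P'},\qquad g_i:=\frac{y^{i-1}P^{(i)}}{(P')^i}\quad(i\ge2)
\]
satisfy $|g|\le C$ and $|g_i|\le C_iN^{2-i}\kappa^{i/2-1}\le C_i'$ on the support of $b$.

Consider the vector field $V=g\,\partial_\lambda$, with formal adjoint $V^*=-V+g_2$. We have
\[
V(P/y)=1,\qquad Vg=-gg_2,\qquad Vg_i=g_{i+1}-ig_2g_i .
\]
So $(V^*)^kb$ is a fixed polynomial in $g$, the $g_i$, and derivatives of $\chi$ and $\zeta$. In particular it is bounded by $C_k$.

By the hypothesis on $\psi$, it is the $k$-th derivative of a Schwartz function $\psi_k$. Then $\psi(TP)=(Ty)^{-k}V^k[\psi_k(TP)]$, and $k$ integrations by parts give the required bound.
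\end{proof}

\subsection{The moment bound}\label{sec:moment}

\begin{prop}\label{prop:moment}
Let $q$ be a trigonometric polynomial of degree at most $L$, with $0\le q\le3$ and mean value $\bar q\ge1$. If $0\le n\le\gamma_0N$ and $T\ge2^{(1-\gamma_0)N}$, then
\[
\int_{I_0}\int_{T\le|\xi|\le2T}\ \prod_{k<N-n}\bigl(1+\cos(\xi\lambda^k)\bigr)\prod_{N-n\le k<N}q(\xi\lambda^k)\,d\xi\,d\lambda\le CT\,\bar q^{\,n}.
\]
\end{prop}

\begin{proof}
Fix $\Phi\in C_c^\infty(\R\setminus\{0\})$ with $\Phi\ge0$ and $\Phi=1$ on $\{1\le|\xi|\le2\}$. Let $\psi(x)=\int\Phi(\xi)e^{i\xi x}\,d\xi$. The integrand in the proposition is nonnegative, so we may replace the domain of integration by the weight $\chi(\lambda)\Phi(\xi/T)$.

The product expands as $\bar q^{\,n}+\sum_Pc(P)e^{i\xi P(\lambda)}$. Here $P$ runs over the polynomials of \S\ref{sec:goodbad}, and $|c(P)|\le w_v(P)$ with $v\equiv3$. The weighted integral therefore equals
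\[
T\,\bar q^{\,n}\,\psi(0)\int\chi\,d\lambda+T\sum_Pc(P)\int\chi(\lambda)\,\psi(TP(\lambda))\,d\lambda .
\]
The bad polynomials contribute $O(T)$ by \eqref{eq:bad}. The good ones have total weight at most $C^N$, so they contribute $O(T)$ by Lemma \ref{lem:ibp}.
\end{proof}

\section{Proof of Poissonian pair correlation}\label{sec:proof}

We now prove Theorems \ref{thm:main} and \ref{thm:local}. The main term comes from frequencies well below $2^N$, which are treated in \S\ref{sec:low}. In \S\ref{sec:reduction} we state a bound for the remaining frequencies and deduce the theorems from it. That bound is proved in \S\ref{sec:high}.

We write $\hat\nu(\xi)=\int e^{i\xi x}\,d\nu(x)$, and drop $\lambda$ from the notation for measures and densities. Thus
\begin{equation}\label{eq:riesz}
|\hat\nu_N(\xi)|^2=2^{-N}\prod_{k<N}\bigl(1+\cos(\xi\lambda^k)\bigr).
\end{equation}
Fix a word $u$ of length $m\ge0$. We write $\omega\in[u]$ if $\omega$ begins with $u$. Let $\nu_N^u$ and $\nu^u$ be the parts of $\nu_N$ and $\nu$ that come from such words, and let $f^u$ be the density of $\nu^u$. Then $|\hat\nu_N^u(\xi)|=2^{-m}|\hat\nu_{N-m}(\lambda^m\xi)|$. Define $R_N^u(s,\lambda)$ in the same way as $R_N(s,\lambda)$, with the extra restriction $\omega\in[u]$. From now on, constants may depend on $m$.

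\subsection{Low frequencies}\label{sec:low}

\begin{lm}\label{lem:low}
Let $0<\gamma\le\min(\gamma_0,\frac1{10})$ and $K=2^{\gamma N}$. For almost every $\lambda\in I_0$ and all large $N$,
\begin{align}
\int_{K\le|\xi|\le2^{N+1}/K}|\hat\nu_N^u\,\hat\nu_N|\,d\xi&\le C_\lambda K^{-\gamma/4},\label{eq:mid}\\
\frac1{2\pi}\int_{|\xi|\le K}\hat\nu_N^u\,\overline{\hat\nu_N}\,d\xi&=\int f^uf\,dx+O_\lambda(K^{-\gamma/4}).\label{eq:mainterm}
\end{align}
Moreover, $\int_{|\xi|\le K}|\hat\nu_N^u\,\hat\nu_N|\,d\xi\le C_\lambda$.
\end{lm}

\begin{proof}
For $t\in\N$ put $N_t=\lceil(1+\gamma/2)t\rceil$. For large $t$ we can apply Proposition \ref{prop:moment} with $N_t$ factors, $n=0$ and $T=2^t$. By \eqref{eq:riesz}, it gives
\[
\int_{I_0}\int_{2^t\le|\xi|\le2^{t+1}}|\hat\nu_{N_t}|^2\,d\xi\,d\lambda\le C2^{-\gamma t/2}.
\]
Multiply by $2^{\gamma t/4}$ and sum over $t$. For almost every $\lambda$ and all $t$, we obtain
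\[
\int_{2^t\le|\xi|\le2^{t+1}}|\hat\nu_{N_t}|^2\,d\xi\le C_\lambda2^{-\gamma t/4}.
\]

The function $|\hat\nu_N|$ decreases with $N$, so the same bound holds with $\nu$, or any $\nu_{N'}$ with $N'\ge N_t$, in place of $\nu_{N_t}$. If $2^t\le2^{N+1}/K$ and $N$ is large, then $N_t\le N-m$. Summing over dyadic shells and using the Cauchy--Schwarz inequality, we get \eqref{eq:mid} and the last assertion. In the same way,
\[
\int_{|\xi|\ge K}|\hat\nu^u\,\hat\nu|\,d\xi\le C_\lambda K^{-\gamma/4}.
\]

For $|\xi|\le K$, the products $\hat\nu_N^u\overline{\hat\nu_N}$ and $\hat\nu^u\overline{\hat\nu}$ differ by $O(K\lambda^N)$. Since $K^2\lambda^N\le K^{-1}$, Plancherel's theorem gives \eqref{eq:mainterm}.
\end{proof}

\subsection{Reduction to the high-frequency bound}\label{sec:reduction}

The heart of the paper is the following estimate.

\begin{prop}\label{prop:high}
There is $c_1>0$, independent of $u$, with the following property. Let $2\le K\le2^{\gamma_0N/2}$. Let $\psi$ be an even continuous function such that $|\psi(x)|\le B(1+|x|)^{-2}$ and $\hat\psi$ is supported in $\{K^{-1}\le|\xi|\le K\}$. Then, for large $N$,
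\[
\int_{I_0}\Bigl|2^{-N}\sum_{\omega\in[u],\ \omega'\ne\omega}\psi\bigl(2^N(x_\omega-x_{\omega'})\bigr)\Bigr|\,d\lambda\le CBK\,2^{-c_1N}.
\]
\end{prop}

We assume it for the moment.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:local}]
Let $\gamma=\min(\frac{\gamma_0}2,\frac{c_1}6,\frac1{10})$ and $K=2^{\gamma N}$. We claim that for almost every $\lambda\in I_0$,
\begin{equation}\label{eq:claim}
R_N^u(s,\lambda)=2s\Bigl(\int f^uf\,dx+O_\lambda(K^{-\gamma/4})\Bigr)
\qquad\text{uniformly for }K^{-1/2}\le s\le K^{1/2}.
\end{equation}
As $R_N^u$ is monotone in $s$, it suffices to prove this for the multiples $s$ of $1/K$ in $[\frac12K^{-1/2},2K^{1/2}]$. There are $O(K^{3/2})$ of them.

For such an $s$, let $S$ be Selberg's majorant or minorant of $1_{[-s,s]}$; see \cite[Chapter~1]{Mo}. It is an even continuous function, $\hat S$ is supported in $[-K,K]$, and
\[
\int|S-1_{[-s,s]}|\,dx=\frac{2\pi}K,\qquad |S(x)|\le C\bigl(1+K\dist(x,[-s,s])\bigr)^{-2}.
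\]
It is enough to show that the sum
\[
\Sigma(S):=2^{-N}\sum_{\omega\in[u],\ \omega'\ne\omega}S\bigl(2^N(x_\omega-x_{\omega'})\bigr)
\]
is equal to the right side of \eqref{eq:claim}. With $\zeta$ as in the proof of Lemma \ref{lem:ibp}, write $S=S_0+S_1$, where $\hat S_0(\xi)=\hat S(\xi)\zeta(K\xi)$.

We first estimate $\Sigma(S_1)$. Both $S$ and the inverse Fourier transform of $\zeta(K\xi)$ are bounded by $CK(1+|x|)^{-2}$. So $S_1$ satisfies the hypotheses of Proposition \ref{prop:high} with $B=CK^2$. By Markov's inequality, the set of $\lambda\in I_0$ for which $|\Sigma(S_1)|>K^{-1}$ for at least one of our $O(K^{3/2})$ functions $S$ has measure
\[
O(K^{11/2}2^{-c_1N})=O(K^{-1/2}).
\]
This is summable in $N$. By the Borel--Cantelli lemma, for almost every $\lambda\in I_0$ and all large $N$, every one of these functions satisfies $|\Sigma(S_1)|\le K^{-1}\le2sK^{-1/2}$.

We turn to $\Sigma(S_0)$. Adding and subtracting the terms $\omega'=\omega$, we find
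\[
\Sigma(S_0)=\frac1{2\pi}\int\hat S_0(2^{-N}\xi)\,\hat\nu_N^u(\xi)\,\overline{\hat\nu_N(\xi)}\,d\xi-2^{-m}S_0(0).
\]
The function $\hat S_0$ is $O(s)$ and vanishes for $|\xi|>2/K$. In particular $S_0(0)=O(s/K)$. For $|\xi|\le1/K$ we have
\[
|\hat S_0(\xi)-2s|\le s^3\xi^2+\frac{2\pi}K=O(sK^{-1/2}).
\]
Now \eqref{eq:claim} follows from Lemma \ref{lem:low}.

By Solomyak's theorem \cite{So}, almost every point of $(\frac12,\frac1{\sqrt2})$ can serve as $\lambda_0$. Countably many of the intervals $I_0$ therefore cover a set of full measure. There are also only countably many words $u$. Taking $u$ to be the empty word in \eqref{eq:claim} gives Theorem \ref{thm:main}.

For Theorem \ref{thm:local}, multiply \eqref{eq:claim} by $h(x_u)$ and sum over all $u$ of length $m$. We have $\sum_uf^u=f$. Both the points $x_\omega$ with $\omega\in[u]$ and the support of $f^u$ lie within $4\lambda^m$ of $x_u$. Letting $N\to\infty$ and then $m\to\infty$, and using the uniform continuity of $h$ on $[0,4]$, we obtain the result.
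\end{proof}

\subsection{Proof of the high-frequency bound}\label{sec:high}

We first fix the constant $L$. The point of the next lemma is that the mean of $|1+z\cos t|$ has no linear term at $z=1$.

\begin{lm}\label{lem:majorant}
There are absolute constants $\eps\in(0,\frac12)$ and $L\in\N$ with the following property. For every complex $z$ with $|z-1|=\eps$, there is a trigonometric polynomial $q_z$ of degree at most $L$ such that
\[
|1+z\cos t|\le q_z(t)\le3,\qquad 1\le\bar q_z\le1+\frac\eps{50}.
\]
\end{lm}

\begin{proof}
For $b>0$ and complex $y$,
\[
0\le|b+y|-b-\operatorname{Re}y\le\min\Bigl(2|y|,\frac{|y|^2}{2b}\Bigr).
\]
Apply this with $b=1+\cos t$ and $y=(z-1)\cos t$, and integrate. Since $\cos t$ has mean zero,
\[
1\le\frac1{2\pi}\int_0^{2\pi}|1+z\cos t|\,dt\le1+C|z-1|^{3/2}.
\]
Choose $\eps$ so that $C\eps^{3/2}\le\eps/100$.

The functions $|1+z\cos t|$ with $|z-1|=\eps$ are uniformly Lipschitz. So for some $L$, each of them is uniformly within $\eps/200$ of its $L$-th Fej\'er mean. Let $q_z$ be this Fej\'er mean plus $\eps/200$.
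\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Put $n=\lfloor\gamma_0N/2\rfloor$. Let $J(\omega,\omega')$ be the number of indices $N-n\le k<N$ with $\omega_k\ne\omega_k'$, and define
\[
E(\lambda,z):=2^{-N}\sum_{\omega\in[u],\ \omega'\ne\omega}z^{J(\omega,\omega')}\,\psi\bigl(2^N(x_\omega-x_{\omega'})\bigr).
\]
We must bound $\int_{I_0}|E(\lambda,1)|\,d\lambda$. We estimate $E$ in two ways on the circle $|z-1|=\eps$, and then pass to its centre.

\smallskip
\textbf{Step 1: counting pairs.} A polynomial $P$ with coefficients $p_k\in\{0,\pm1\}$ is the difference $x_\omega-x_{\omega'}$ for exactly $2^{N-\sum|p_k|}$ pairs of words. Let $v(0)=1$, let $v(\pm1)=|z|/2$, and let $v=0$ elsewhere. Then
\[
|E(\lambda,z)|\le B\sum_Pw_v(P)\bigl(1+2^N|P(\lambda)|\bigr)^{-2}.
\]
Apply Lemma \ref{lem:count} with $T=2^N$. Since $\|v\|_{\ell^1}=1+|z|$ and $2^{-\gamma_0N}\le2^{-n}$, we get
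\begin{equation}\label{eq:physical}
\int_{I_0}|E(\lambda,z)|\,d\lambda\le CB\Bigl(\frac{1+|z|}2\Bigr)^n .
\end{equation}

\smallskip
\textbf{Step 2: the Fourier side.} Restore the terms $\omega'=\omega$, which add up to $2^{-m}\psi(0)$, and apply Fourier inversion to $\psi$. The sum over pairs of words then factors over the digits:
\begin{multline*}
E(\lambda,z)+2^{-m}\psi(0)\\
=\frac{2^{-N}}{2\pi}\int\hat\psi(2^{-N}\xi)\,G(\xi)\prod_{m\le k<N-n}\bigl(1+\cos(\xi\lambda^k)\bigr)\prod_{N-n\le k<N}\bigl(1+z\cos(\xi\lambda^k)\bigr)\,d\xi .
\end{multline*}
Here $G(\xi)=2^{-m}\sum_{u'\in\{0,1\}^m}e^{i\xi(x_u-x_{u'})}$ has modulus at most $1$, and $|\hat\psi|\le2B$.

Take absolute values, bound $|1+z\cos|$ by $q_z$, and substitute $\eta=\lambda^m\xi$. The variable $\eta$ is confined to $2^{N-m}/K\le|\eta|\le2^NK$. For large $N$, Proposition \ref{prop:moment} applies with $N-m$ factors on each dyadic shell of this range. The sizes $T$ of these shells add up to $O(2^NK)$. Hence
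\begin{equation}\label{eq:fourier}
\int_{I_0}|E(\lambda,z)|\,d\lambda\le CBK\Bigl(1+\frac\eps{50}\Bigr)^n,\qquad|z-1|=\eps .
\end{equation}

\smallskip
\textbf{Step 3: subharmonicity.} Choose a measurable function $b$ with $|b|=1$ and $b(\lambda)E(\lambda,1)=|E(\lambda,1)|$. Then
\[
F(z):=\int_{I_0}b(\lambda)E(\lambda,z)\,d\lambda
\]
is a polynomial in $z$, and $F(1)$ is the quantity to be bounded.

Write $z=1+\eps e^{i\phi}$. On the third of the circle where $\cos\phi\le-\frac12$, we have
\[
|z|^2\le1-\eps+\eps^2\le1-\frac\eps2,\qquad\text{and so}\qquad\frac{1+|z|}2\le1-\frac\eps8 .
\]
Use \eqref{eq:physical} on this arc and \eqref{eq:fourier} on the other two thirds. Since $\log|F|$ is subharmonic,
\begin{align*}
\log|F(1)|&\le\frac1{2\pi}\int_0^{2\pi}\log|F(1+\eps e^{i\phi})|\,d\phi\\
&\le\log(CBK)-\frac13\cdot\frac{\eps n}8+\frac23\cdot\frac{\eps n}{50}
\le\log(CBK)-\frac{\eps n}{40}.
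\end{align*}
This proves the proposition with $c_1=\eps\gamma_0/80$.
\end{proof}

\section{Proof of the Khintchine theorem}\label{sec:khintchine}

This section deduces Theorem \ref{thm:khintchine} from Theorem \ref{thm:local}. The passage from well-separated points to a Khintchine theorem follows Baker \cite{Ba1,Ba3}. Our contribution is that a positive proportion of the points is well separated at \emph{every} large level $N$, in every interval.

The convergent case is the Borel--Cantelli lemma. So assume that $\sum_N2^N\Psi(N)=\infty$, and let $\lambda$ satisfy the conclusion of Theorem \ref{thm:local}, with $f=f_\lambda\in L^2$. By the theorem of Mauldin and Simon \cite{MS}, an absolutely continuous Bernoulli convolution is equivalent to Lebesgue measure on its support. Thus $f>0$ almost everywhere on $[0,\frac1{1-\lambda}]$.

Let $V\subset(0,\frac1{1-\lambda})$ be a closed interval, and put
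\[
A=\int_Vf\,dx,\qquad B=\int_Vf^2\,dx,\qquad s=\frac A{8B}.
\]
There are $(A+o(1))2^N$ words $\omega$ with $x_\omega\in V$. Apply Theorem \ref{thm:local} to continuous majorants of $1_V$. It shows that at most $(\frac A4+o(1))2^N$ of these words have some $\omega'\ne\omega$ with $|x_\omega-x_{\omega'}|\le s2^{-N}$. Let $Y_N$ be the set of points $x_\omega\in V$ that remain. Its elements are more than $s2^{-N}$ apart, and for large $N$,
\[
\tfrac12A2^N\le\#Y_N\le2A2^N .
\]

Put $t_N=\min(2^N\Psi(N),s)$, so that $\sum t_N=\infty$, and define
\[
U_N=\bigcup_{y\in Y_N}[y,\ y+t_N2^{-N}].
\]
The union is disjoint, so $\frac12At_N\le\Leb(U_N)\le2At_N$. If $M<N$, each interval of $U_M$ meets at most $2+t_M2^{N-M}/s$ intervals of $U_N$. Therefore, for large $M$,
\[
\Leb(U_M\cap U_N)\le4A\,2^{M-N}t_N+\frac{2A}s\,t_Mt_N .
\]
The Kochen--Stone inequality \cite{KS} states that, when $\sum\Leb(U_N)=\infty$,
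\[
\Leb\bigl(\limsup U_N\bigr)\ge\limsup_{Z\to\infty}\frac{\bigl(\sum_{N\le Z}\Leb(U_N)\bigr)^2}{\sum_{M,N\le Z}\Leb(U_M\cap U_N)}.
\]
In our case the right side is at least $(A/2)^2/(2A/s)=As/8$. Since $\limsup U_N\subset W_\lambda(\Psi)\cap V$, we conclude that
\[
\Leb\bigl(W_\lambda(\Psi)\cap V\bigr)\ge\frac{\bigl(\int_Vf\bigr)^2}{64\int_Vf^2}.
\]

Let $V$ shrink to a Lebesgue point of both $f$ and $f^2$ at which $f>0$. The right side is then $(\frac1{64}+o(1))\Leb(V)$. So $W_\lambda(\Psi)$ has positive lower density at almost every point of $[0,\frac1{1-\lambda}]$. By the Lebesgue density theorem, it has full measure. \qed

\begin{thebibliography}{99}

\bibitem{Ba1} S. Baker, \emph{Approximation properties of $\beta$-expansions}, Acta Arith. 168 (2015), 269--287.

\bibitem{Ba2} S. Baker, \emph{Approximation properties of $\beta$-expansions II}, Ergodic Theory Dynam. Systems 38 (2018), 1627--1641.

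\bibitem{Ba3} S. Baker, \emph{Overlapping iterated function systems from the perspective of metric number theory}, Mem. Amer. Math. Soc. 287 (2023).

\bibitem{BBBP} F. Beaucoup, P. Borwein, D. W. Boyd and C. Pinner, \emph{Multiple roots of $[-1,1]$ power series}, J. London Math. Soc. 57 (1998), 135--147.

\bibitem{BS} I. Benjamini and B. Solomyak, \emph{Spacings and pair correlations for finite Bernoulli convolutions}, Nonlinearity 22 (2009), 381--393.

\bibitem{Er} P. Erd\H os, \emph{On a family of symmetric Bernoulli convolutions}, Amer. J. Math. 61 (1939), 974--976.

\bibitem{Fu} J. Fu, \emph{Linear response for Bernoulli convolutions}, arXiv:2604.20883.

\bibitem{Ga} A. M. Garsia, \emph{Arithmetic properties of Bernoulli convolutions}, Trans. Amer. Math. Soc. 102 (1962), 409--432.

\bibitem{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.

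\bibitem{KK} S. Kittle and C. Kogler, \emph{On $L^p$ density of self-similar measures and Bernoulli convolutions}, arXiv:2611.17277.

\bibitem{KS} S. Kochen and C. Stone, \emph{A note on the Borel--Cantelli lemma}, Illinois J. Math. 8 (1964), 248--251.

\bibitem{MS} R. D. Mauldin and K. Simon, \emph{The equivalence of some Bernoulli convolutions to Lebesgue measure}, Proc. Amer. Math. Soc. 126 (1998), 2733--2736.

\bibitem{Mo} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conference Series 84, Amer. Math. Soc., 1994.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000), 193--251.

\bibitem{PoS} M. Pollicott and K. Simon, \emph{The Hausdorff dimension of $\lambda$-expansions with deleted digits}, Trans. Amer. Math. Soc. 347 (1995), 967--983.

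\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. 194 (1998), 61--70.

\bibitem{Sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019), 319--391.

\bibitem{So} B. Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H os problem)}, Ann. of Math. 142 (1995), 611--625.

\end{thebibliography}

\end{document}
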